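\documentclass{amsart}
\usepackage{amssymb}
\title[Partial regularity for a parabolic Bernoulli problem]{Optimal partial regularity for a parabolic free boundary problem with Bernoulli type condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification.\/} Primary 35R35, Secondary 35K55, 35B65.}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\cL{{\mathcal L}}
\def\cH{{\mathcal H}}
\def\ep{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
We study the flame propagation problem
$$\Delta u-\partial_t u=0 \textrm{ in } \{u>0\}\>,\quad |\nabla u|=1 \textrm{ on } \partial\{u>0\}$$
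in $\R^n\times(0,\infty)$. By a theorem of J. Andersson-G.S. Weiss, flat free boundaries have a H\"older continuous space normal. This leaves a closed singular set of unknown size.

We show that for {\em every} non-negative, compactly supported Lipschitz initial function there is a largest domain variation solution, and that its free boundary is $C^\infty$ outside a closed set of parabolic Hausdorff dimension at most $n-1$. The bound is attained. In particular this solution satisfies the free boundary condition in the sense of distributions, with multiplicity one. For generic initial data it is the only solution. We also remove the assumption on the order parameter from the flatness theorem. The core of the proof is an instability of the points of highest density.
\end{abstract}
\maketitle

\section{Introduction}
The problem
\begin{equation}\label{bernoulli}
\Delta u-\partial_t u=0 \textrm{ in } \{u>0\}\>,\quad |\nabla u|=1 \textrm{ on } \partial\{u>0\}
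\end{equation}
describes a premixed flame of high activation energy (\cite{BL}), the free boundary being the flame front. It is the formal limit as $\varepsilon\to0$ of
\begin{equation}\label{perturb}
\Delta u_\varepsilon-\partial_t u_\varepsilon=\tfrac1\varepsilon\,\beta(u_\varepsilon/\varepsilon)\>,
\end{equation}
where $\beta\in C^1_0([0,1])$ is positive in $(0,1)$ and has integral $1/2$. Fronts collide and components vanish in finite time, so singularities cannot be avoided. This paper is about how many there are.

We begin with what is known in the stationary case. For energy minimizers, H.W. Alt-L.A. Caffarelli \cite{AC} proved that the free boundary is regular up to an $\cH^{n-1}$-null set. Without minimality this is false: the functions
\begin{equation}\label{double}
\theta|x_n|\>,\quad 0<\theta\le1\>,
\end{equation}
are limits of (\ref{perturb}), and all their free boundary points are singular. There are also degenerate points, at which $u$ grows less than linearly. D. Kriventsov-G.S. Weiss \cite{KW} showed that the free boundary of a stationary variational solution nevertheless has locally finite $\cH^{n-1}$-measure, and that degenerate points carry no mass of $\Delta u$. F. Abedin-W.M. Feldman-K. Stinson \cite{AFS} proved that in the plane, largest stationary subsolutions are classical.

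For the time-dependent problem, L.A. Caffarelli-J.L. V\'azquez \cite{CV} obtained uniform estimates for (\ref{perturb}). For a class of data with receding supports they showed that the limit is a distributional solution, that is, $\Delta u-\partial_tu$ is the surface measure on the fronts. Viscosity solutions were studied in \cite{CLW} and \cite{Kim}, and uniqueness fails in general (\cite{PY}). For general data, G.S. Weiss \cite{W} proved that every limit is a solution in the sense of domain variations. This is a pair $(u,\chi)$ with an order parameter $\chi\ge\chi_{\{u>0\}}$. His formula for $\Delta u-\partial_tu$ contains two terms besides the surface measure, one on the points modelled on (\ref{double}) and one on the degenerate points. J. Andersson-G.S. Weiss \cite[Theorem 8.4]{AW} then proved that the free boundary has a H\"older continuous space normal wherever $\{\chi>0\}$ is flat from one side and $|\nabla u|$ does not much exceed $1$. Hence the singular set is closed. Recently H. Liu-S. Munoz-Z. Zhao \cite{LMZ} analyzed the first singularities of classical solutions under a Type I assumption. To our knowledge, for general data no dimension bound for the singular set has been available, nor the existence of a distributional solution.

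Our main result, Theorem \ref{theo:main}, gives the optimal bound in every dimension and for all data:

\smallskip
{\em For each non-negative $u^0\in C^{0,1}_0(\R^n)$ there is a largest solution with initial data $u^0$. Its free boundary is a $C^\infty$-hypersurface outside a closed set of parabolic Hausdorff dimension at most $n-1$.}
\smallskip

\noindent The free boundary itself has dimension $n+1$, and the value $n-1$ is attained by a shell that vanishes on a sphere. The largest solution is a limit of (\ref{perturb}), with initial data converging uniformly to $u^0$. It is a distributional solution, and for $n\le2$ it is smooth at almost every time (Corollary \ref{cor:weak}). In an increasing family of data, it is the only solution for all but countably many members (Corollary \ref{cor:generic}).

Several steps hold for all solutions with bounded space gradient. We show that $\chi=\chi_{\{u>0\}}$ unless $u\equiv0$ (Corollary \ref{cor:chi}). We extend the theorem of \cite{AW}: flatness of $\{u>0\}$ alone suffices, and it implies $C^\infty$-regularity up to the final time (Theorem \ref{theo:flat}). Moreover the singular points of density less than $1$ have dimension at most $n-1$ (Proposition \ref{prop:strat}). At the points of density $1$ some further assumption is needed, by (\ref{double}). For solutions other than the largest one we prove only that these points have dimension at most $n+1$.

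These steps adapt known tools: the monotonicity formula of \cite{W}, the frequency formula of \cite{VW} and \cite{KW} in the Gaussian setting of \cite{Poon}, the improvement of flatness of D. De Silva \cite{DS}, and dimension reduction as in \cite{White}. The new part is in Sections \ref{sec:sep} and \ref{sec:timelike}. We compare the largest solution with a slightly larger one, and follow their separation from a point of density $1$ through increasing scales. At each scale the separation loses at most a fixed factor. At a scale where another such point lies in the future, it gains an arbitrarily large factor. As the two solutions are close at scale one, scales of the second kind must be rare. The points of density $1$ are therefore essentially spacelike, which lowers their dimension by two.

Ordered families of solutions were used to bound singular sets in \cite{FRS}, and separation estimates to exclude higher multiplicity in mean curvature flow in \cite{BK}. The instability at degenerate points is a time-dependent relative of the non-degeneracy of stable solutions in \cite{KaW}.

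\section{Notation}
We write $X=(x,t)$ and $Y=(y,s)$ for points of $\R^{n+1}$, and $x=(x',x_n)$. We use the parabolic norm $|X|=\max(|x|,|t|^{1/2})$ and the cylinders
$$Q_r(X)=B_r(x)\times(t-r^2,t+r^2)\>,\quad Q_r^-(X)=B_r(x)\times(t-r^2,t]\>.$$
The parabolic boundary of a cylinder $Q$ is $\partial_pQ$. By $\dim$ we mean Hausdorff dimension with respect to the parabolic norm. The heat operator is $\cL=\Delta-\partial_t$, and $G(x,\tau)=(4\pi\tau)^{-n/2}\exp(-|x|^2/4\tau)$. For $u\ge0$ we put
$$S(u)=\overline{\{u>0\}}\>,\quad \Gamma(u)=\partial\{u>0\}\>,\quad u_{X,r}(y,s)=u(x+ry,t+r^2s)/r\>.$$
Homogeneity refers to parabolic dilations. A point of $\Gamma$ is {\em regular} if in a neighborhood of it, after a rotation, $\{u>0\}=\{x_n>f(x',t)\}$ with $f\in C^\infty$, and $u$ is a classical solution of (\ref{bernoulli}), smooth up to the graph. The other points of $\Gamma$ form the closed {\em singular set} $\Sigma$. Unless stated otherwise, constants $c,C>0$ depend on $n$ and the constant $L$ below.

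\section{Notion of solution and preliminaries}
We keep only a part of the conditions in \cite[Definition 3.2]{AW}.
\begin{definition}\label{solution}
Let $a\ge-\infty$ and $L\ge1$. We call $(u,\chi)$, or just $u$, a {\em solution} in $\R^n\times(a,\infty)$ if, with $E:=|\nabla u|^2+\chi$:

1) $u\ge0$ is continuous, $|\nabla u|\le L$, $\partial_tu\in L^2_{\rm loc}$, and $u$ is caloric in $\{u>0\}$. Moreover $\chi\in\{0,1\}$ and $\chi\ge\chi_{\{u>0\}}$ a.e.

2) $\iint\big(E\dv\xi-2\nabla u\,D\xi\,\nabla u-2\partial_tu\,\nabla u\cdot\xi\big)=0$ for all $\xi\in C_0^\infty$.

3) $\partial_tE\le2\dv(\partial_tu\nabla u)$ in the sense of distributions.

4) $\limsup_{\{u>0\}\ni Y\to X}|\nabla u(Y)|\le1$ for each $X\in\Gamma$.
\end{definition}
The solutions of \cite{AW} and \cite{W} have these properties if their space gradient is bounded; see items 1), 3), 4), 7c) of \cite[Definition 3.2]{AW}, and \cite[Lemma 8.2]{AW}.

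The defect in 3) is a non-negative measure which equals $2|\partial_tu|^2$ in $\{u>0\}$. Since $\partial_tu=0$ a.e. in $\{u=0\}$, we have
\begin{equation}\label{energy}
\partial_tE\le2\dv(\partial_tu\nabla u)-2|\partial_tu|^2\>.
\end{equation}
Testing with a cut-off function gives $\int_t^{t+r^2}\!\int_{B_r(x)}|\partial_tu|^2\le Cr^n$. Averaging over balls we deduce
\begin{equation}\label{holder}
|u(x,t)-u(x,s)|\le C|t-s|^{1/2}\>.
\end{equation}
These estimates are local. By 1), $\cL u$ is a non-negative measure on $\Gamma$, and
\begin{equation}\label{square}
\cL u(Q_r(X))\le Cr^{n+1}\>,\qquad \cL(u^2)=2|\nabla u|^2\>.
\end{equation}

The first lemma turns 4) into a linear estimate. The case $K>0$ will be the source of instability.
\begin{lemma}\label{lem:grad}
Let $u$ be a solution with $|\nabla u|\le L$ in $Q_r^-(X)$. Let $K\ge0$ and $m,\kappa>0$ satisfy $Km\le1-\kappa$, and suppose that $|\nabla u|\le1-Km$ on $\{u=m\}\cap Q^-_r(X)$. Then
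$$|\nabla u|\le1-Ku+C(n,L,\kappa)\,u/r\quad\textrm{in } Q^-_{r/2}(X)\cap\{0<u<m\}\>.$$
In particular $|\nabla u|\le1+Cu/r$ in $Q^-_{r/2}(X)$, and solutions in $\R^{n+1}$ satisfy $|\nabla u|\le1$.
\end{lemma}
\begin{proof}
Let $r=1$ and $z=|\nabla u|-1+Ku$. In $\{0<u<m\}$ we have $z\le L$, and where $z>0$ we have $|\nabla u|>\kappa$ and $\cL z\ge0$. It suffices to consider the set $\{0<u<\min(m,1/4)\}$. Take a cut-off function $0\le\zeta\le1$ which vanishes on $\partial_pQ^-_1(X)$ and equals $1$ in $Q^-_{1/2}(X)$, and let $A\ge8L$.

Suppose that $\zeta^2z-A(u-u^{3/2})$ has a positive supremum. By 4) and the assumptions it is attained at a point of the set. At that point $\zeta^2\nabla z=A(1-\frac32u^{1/2})\nabla u-2\zeta z\nabla\zeta$, so that
$$0\ge\cL\big(\zeta^2z-A(u-u^{3/2})\big)\ge\tfrac34A\kappa^2u^{-1/2}-CA/\zeta\>.$$
We also have $L\zeta^2\ge Au/2$ there, that is, $u^{-1/2}\ge\sqrt{A/2L}/\zeta$. This is a contradiction for large $A$. For the last statement take $K=0$ and $m$ large.
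\end{proof}

\begin{lemma}[cf. \cite{W}]\label{lem:compact}
Let $(u_k,\chi_k)$ be solutions with the same $L$, and let $u_k$ be locally bounded. Then a subsequence converges to a solution: $u_k$ locally uniformly, and $\nabla u_k,\chi_k$ in $L^2_{\rm loc}$.
\end{lemma}
\begin{proof}
By (\ref{holder}) we may assume that $u_k\to u$ locally uniformly and $\partial_tu_k\rightharpoonup\partial_tu$. The identity in (\ref{square}) holds for $u_k$ and for $u$, so the gradients converge strongly. Mollifying $u_k$ in 2) gives $|\nabla\chi_k|\le2L\,\cL u_k$ as measures. By 3), the functions $t\mapsto\int E_k\zeta\,dx$ are bounded in $BV_{\rm loc}$ for each $\zeta\in C_0^\infty(\R^n)$. Hence $\chi_k$ is compact in $L^1_{\rm loc}$. Now 1)--3) pass to the limit, and so does 4) by Lemma \ref{lem:grad}.
\end{proof}

Given $X$ and $0<\tau<t-a$, let $\langle f,g\rangle=\int(fg)(y,t-\tau)\,G(y-x,\tau)\,dy$, with norm $\|\cdot\|$. We put $Zu=(y-x)\cdot\nabla u-2\tau\partial_tu$ and
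$$H=\|u\|^2,\quad D=2\tau\|\nabla u\|^2,\quad V=2\tau\langle1-\chi,1\rangle,\quad W=1+\frac{D-V-H}{2\tau}\>.$$
A subscript indicates the center $X$. Thus $W=\langle E,1\rangle-H/2\tau$.
\begin{theorem}[Monotonicity formula, cf. \cite{W}]\label{mon}
In the sense of distributions,
\begin{equation}\label{ident}
\tau H'=D=\langle Zu,u\rangle\>,\qquad\tau(D-V)'\ge\|Zu\|^2-V\>,
\end{equation}
and consequently $2\tau^2W'\ge\|Zu-u\|^2$.
\end{theorem}
\begin{proof}
The identities follow from (\ref{square}). Next test (\ref{energy}) with $G$ and use 2) with $\xi=\nabla G$. Since $D^2G=\nabla G\otimes\nabla G/G-G\,{\rm Id}/2\tau$, we obtain
$$\langle E,1\rangle'\ge2\|\partial_tu+\nabla u\cdot\nabla G/G\|^2-\|\nabla u\|^2/\tau=(\|Zu\|^2-D)/2\tau^2\>.$$
As $D-V=2\tau(\langle E,1\rangle-1)$, this is the inequality in (\ref{ident}).
\end{proof}
If $u(X)=0$, the {\em density} $\Theta(X)=W_X(0+)$ is finite. It is upper semicontinuous, jointly in the zero $X$ and in the solution. A {\em blow-up limit} at $X$ is a limit of $u_{X,r}$ along a sequence $r\to0$; it satisfies $W_0\equiv\Theta(X)$. Whenever $W_0$ is constant, the solution is homogeneous of degree $1$ in $\{t<0\}$. Then $D=H$, and therefore $W_0=\langle\chi,1\rangle$.

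We shall use two more facts. First, suppose that $u$ is homogeneous of degree $1$ in the past of both $0$ and $Y$, where $s\le0$. Then
\begin{equation}\label{spine}
y\cdot\nabla u=0\quad\textrm{and}\quad s\,\partial_tu=0\quad\textrm{in }\{t<0\}\>.
\end{equation}
Indeed, the difference of the Euler equations is $y\cdot\nabla u+2s\partial_tu=0$, and the two terms have different degrees. Second, the logarithmic Sobolev inequality \cite{Gross} says that the Gaussian entropy of $u^2$ is at most $2D$. By Jensen's inequality it follows that
\begin{equation}\label{logsob}
\langle\chi_{\{u>0\}},1\rangle\ge\exp(-2D/H)\quad\textrm{if } H>0\>.
\end{equation}

\begin{lemma}\label{lem:density}
We have $e^{-2}\le\Theta\le1$ on $\Gamma$. If $X\in\Gamma$ and $\Theta(X)<1$, then no blow-up limit at $X$ vanishes identically in $\{t<0\}$.
\end{lemma}
\begin{proof}
If a blow-up limit vanishes in $\{t<0\}$, then by 2) its $\chi$ does not depend on $x$ there, so $\Theta\in\{0,1\}$. Otherwise $e^{-2}\le\Theta\le1$ by (\ref{logsob}).

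It remains to exclude $\Theta(X)=0$. Let $\{u>0\}\ni Y_k\to X$, let $X_k$ be a zero of $u$ nearest to $Y_k$, and let $d_k=|X_k-Y_k|$. A limit of $u_{X_k,d_k}$ has $W_0\le0$ by monotonicity, hence $W_0\equiv0$. So $u$ and $\chi$ vanish in the limit for $t<0$. By the maximum principle and 3) they vanish for all $t$. This contradicts $\chi=1$ in $Q_{d_k}(Y_k)$.
\end{proof}

\section{A frequency formula at points of highest density}
In this section $u\not\equiv0$. We extend the frequency formula of \cite[Section 4]{KW} to the time-dependent case. Let $N=(D-V)/H$ and $\eta_X(r)=H_X(r^2)^{1/2}$.
\begin{theorem}\label{freq}
Let $u(X)=0$ and $\Theta(X)=1$. Then $H>0$, $N\ge1$ and
\begin{equation}\label{eq:freq}
\tau N'\ge\|Zu-Nu\|^2/H\>.
\end{equation}
The function $\eta_X(r)/r$ is non-decreasing. If $N(r_0^2)\le\Lambda$, then for $r\le r_0$
\begin{equation}\label{doubling}
\log\frac{\eta_X(r)^2}{\eta_X(r/2)^2}=\int_{r^2/4}^{r^2}\frac DH\,\frac{d\tau}\tau\le C(\Lambda)\>.
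\end{equation}
\end{theorem}
\begin{proof}
The function $H$ is non-decreasing, and it is not identically zero by the maximum principle. Where $H>0$, the inequality $W\ge1$ means $N\ge1$. In particular $D\ge H$, so $H/\tau$ is non-decreasing. From (\ref{ident}) we get
$$\tau HN'\ge\|Zu\|^2-V-ND=\|Zu-Nu\|^2+(N-1)V\>,$$
which gives (\ref{eq:freq}). Since $\langle Zu-Nu,u\rangle=V$, we also have $(V/H)^2\le\tau N'$. Hence $\tau(\log H)'=D/H=N+V/H$ is square integrable with respect to $d\tau/\tau$ over bounded intervals in $\log\tau$, with a bound depending only on $\Lambda$ and the length. This shows that $H$ cannot reach $0$, and proves (\ref{doubling}).
\end{proof}

\begin{corollary}\label{cor:chi}
We have $\chi=\chi_{\{u>0\}}$ a.e. Every point of $S(u)$ is a limit of earlier points of $S(u)$.
\end{corollary}
\begin{proof}
Suppose that $X\in\{u=0,\chi=1\}$ is a point of parabolic Lebesgue density $1$ of this set. Then $\Theta(X)=1$. The mean of $\langle\chi_{\{u>0\}},1\rangle$ over $(r^2/4,r^2)$ tends to $0$, contrary to (\ref{logsob}) and (\ref{doubling}). This proves the first statement. If $u=0$ in some $Q^-_r(X)$, it follows that $\Theta(X)=0$, so $X\notin S(u)$ by Lemma \ref{lem:density}.
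\end{proof}

Let $\Sigma_1=\{X\in\Gamma:\Theta(X)=1\}$. These points are singular, since regular points have density $1/2$. On $\Sigma_1$ we define $\theta(X)=\lim_{r\to0}\eta_X(r)/(\sqrt2\,r)$.
\begin{lemma}\label{lem:class}
Let $X\in\Sigma_1$. Then $\theta(X)\le1$, and each blow-up limit at $X$ equals $\theta(X)|x\cdot\nu|$ in $\{t\le0\}$ for some unit vector $\nu$.
\end{lemma}
\begin{proof}
A blow-up limit $u_0$ has $\chi=1$ in $\{t<0\}$. Assume that $u_0\not\equiv0$. By the strong maximum principle it has a zero $Y$ with $s<0$. At any such zero $W_Y(0+)=1$, and by homogeneity $W_Y(\infty)=W_0=1$. So $u_0$ is homogeneous about $Y$. By (\ref{spine}), $u_0$ is stationary in $\{t<0\}$, and its zero set is a linear subspace along which it is invariant. Subspaces of codimension at least $2$ are removable for harmonic functions, so this is a hyperplane. By 2) the slopes on both sides agree, and by 4) they are at most $1$.
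\end{proof}

\begin{lemma}\label{lem:growth}
Let $X\in\Sigma_1$, $N_X(r_0^2)\le\Lambda$, $R\ge1$ and $r\le c\,r_0$. With constants depending also on $\Lambda$ and $R$,
$$\sup_{Q_{Rr}(X)}u\le C\eta_X(r)\>,\quad\sup_{Y\in Q_{Rr}(X)}\eta_Y(r)\le C\eta_X(r)\>,\quad\cL u(Q_r^-(X))\ge c\,r^n\eta_X(r)\>.$$
\end{lemma}
\begin{proof}
We bound $u$ by the caloric extension of $u(\cdot,t-\rho^2)$ and apply the Cauchy-Schwarz inequality. This gives
\begin{equation}\label{gauss}
u(Y)^2\le C\eta_X(\rho)^2\exp(|y-x|^2/\rho^2)\quad\textrm{for }|s-t|\le\rho^2/2\>.
\end{equation}
The first two estimates follow from (\ref{gauss}) with $\rho=8Rr$ and from (\ref{doubling}).

Suppose that the third fails. Then we find normalized functions $U_k=u_k(x_k+r_k\cdot,t_k+r_k^2\cdot)/\eta_{X_k}(r_k)$ with $\cL U_k(Q_1^-)\to0$. They are subcaloric and locally bounded, so a subsequence converges in $L^2(Q^-_1)$ to a caloric $U\ge0$. Since $\eta(r)/r$ is monotone, $U\le C\rho$ in $Q^-_\rho$ for small $\rho$. Thus $U=0$ by Harnack's inequality. On the other hand $\|U_k\|^2\ge\tau^C$ for $\tau\le1/2$ by (\ref{doubling}), and by (\ref{gauss}) the part of this integral outside $B_{1/2}$ is at most $Ce^{-c/\tau}$. For small $\tau$ this is a contradiction.
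\end{proof}

\begin{lemma}\label{lem:plane}
For all $\Lambda,b\ge1$ there is $\ep>0$ with the following property. Let $F\subset\Sigma_1$ satisfy
\begin{equation}\label{pinch}
N_X(r_0^2)\le\min(\Lambda,N_X(0+)+\ep)\quad\textrm{for all }X\in F\>.
\end{equation}
Then for $X\in F$ and $r\le\ep r_0$, the space projection of $F\cap Q_r(X)$ lies within distance $r/b$ of a hyperplane.
\end{lemma}
\begin{proof}
Suppose not, and normalize as in the last proof. We obtain functions $U_k$ and points $X^0_k=0,X_k^1,\dots,X^n_k\in Q_1$. The points converge to points $X^i$ with $x^1,\dots,x^n$ linearly independent, and their frequencies converge to constants $N_i\in[1,\Lambda]$. By Lemma \ref{lem:growth} and (\ref{square}), $U_k$ and $\nabla U_k$ are bounded in $L^2_{\rm loc}$. By (\ref{eq:freq}),
$$(x-x^i_k)\cdot\nabla U_k+2(t-t^i_k)\partial_tU_k-N_iU_k\to0\quad\textrm{in }L^2_{\rm loc}(\{t<t^i\})\>.$$
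The case $i=0$ bounds $\partial_tU_k$. Hence a subsequence converges in $L^2_{\rm loc}(\{t<0\})$ to a function $U$ which is homogeneous of degree $N_0$. We have $U\not\equiv0$, since (\ref{gauss}) controls the tails of the Gaussian integrals. Subtracting the relations gives
\begin{equation}\label{twopoint}
x^i\cdot\nabla U_k+2t^i\partial_tU_k+(N_i-N_0)U_k\to0\quad\textrm{in }L^2_{\rm loc}(\{t<-1\})\>.
\end{equation}
In the limit the three terms have different degrees, so each of them vanishes. Thus $U=c|t|^{N_0/2}$ with $c>0$, and then $t^i=0$ and $N_i=N_0$. Now (\ref{twopoint}) shows that $\nabla U_k\to0$ strongly. By (\ref{square}) we get $\cL(U^2)=0$ in $\{t<-1\}$, which is false.
\end{proof}
In particular $F\cap Q_r(X)$ is covered by $C(n)b^{n+1}$ cylinders of radius $r/b$. Since $\Sigma_1$ is a countable union of such sets $F$ and $b$ is arbitrary, $\dim\Sigma_1\le n+1$.

\section{One-sided flatness implies smoothness}
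Corollary \ref{cor:chi} lets us treat solutions by viscosity methods. For the stationary counterpart of the first lemma see \cite{KW} and \cite{AFS}.
\begin{lemma}\label{lem:visc}
Let $u(X)=0$, and let $\varphi$ be smooth with $\varphi(X)=0$.

a) If $u\ge\varphi$ in some $Q_r^-(X)$, then $|\nabla\varphi(X)|\le1$.

b) If $X\in\Gamma$, $u\le\varphi_+$ in some $Q_r^-(X)$ and $\cL\varphi(X)<0$, then $|\nabla\varphi(X)|\ge1$.
\end{lemma}
\begin{proof}
Part a) follows from Lemma \ref{lem:grad}. In b) the set $\{\varphi<0\}$ has positive density in the past of $X$. This is clear if $\nabla\varphi(X)\ne0$. Otherwise it holds because $D^2\varphi(X)\ge0$ and $\partial_t\varphi(X)\le0$ cannot both be true. By Corollary \ref{cor:chi}, $\Theta(X)<1$.

A blow-up limit therefore satisfies $0\not\equiv u_0\le(\nabla\varphi(X)\cdot x)_+$ in $\{t<0\}$. Since $D=H$, the odd reflection of $u_0(\cdot,-1)$ gives equality in the Gaussian Poincar\'e inequality, so it is linear. Thus $u_0=a(x\cdot\nu)_+$ with $0<a\le|\nabla\varphi(X)|$, and 2) yields $a=1$.
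\end{proof}

\begin{lemma}\label{lem:comp}
Let $u$ be a solution, $S=S(u)$ and $Q=B\times(t_1,t_2]$, where $B$ is a ball. Let $\varphi\in C(\overline Q)$ satisfy $\varphi>u$ on $S\cap\partial_pQ$. Suppose that near each point $X\in S\cap Q$ with $\varphi(X)=u(X)$ the function $\varphi$ is smooth and $\cL\varphi\le0$, and that $|\nabla\varphi(X)|<1$ if in addition $u(X)=0$. Then $\varphi>u$ on $S\cap\overline Q$.
\end{lemma}
\begin{proof}
Otherwise there is, by Corollary \ref{cor:chi}, a first time $t_*$ of contact on $S$, with $\varphi\ge u$ on $S\cap\{t\le t_*\}$. The same is true for $\varphi+\ep(t-t_*)$ with small $\ep>0$, and its first contact points accumulate at contact points of $\varphi$. This function is strictly supercaloric there. So the contact occurs on $\Gamma$, and Lemma \ref{lem:visc} b) gives a contradiction.
\end{proof}

We say that $u$ is {\em $\ep$-flat} in direction $\nu$ if $0\in\Gamma$ and $(x\cdot\nu-\ep)_+\le u\le(x\cdot\nu+\ep)_+$ in $Q_1^-$. The next proof follows the scheme of \cite{DS}. A reflection replaces the Harnack inequality used there.
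\begin{proposition}\label{prop:flat}
There is $\ep_0(n)>0$ such that if $u$ is $\ep_0$-flat in direction $e_n$, then in $Q^-_{1/2}$ the set $\{u>0\}$ is the supergraph of a $C^\infty$-function of $(x',t)$, and $u$ is a classical solution, smooth up to the graph.
\end{proposition}
\begin{proof}
{\bf Step 1 (Improvement of flatness):} Let $\alpha\in(0,1)$. We claim that there is $r(n,\alpha)\in(0,1/4)$ such that for small $\ep$, $\ep$-flatness of $u$ implies $\ep r^\alpha$-flatness of $u_{0,r}$ in a direction $\nu$ with $|\nu-e_n|\le C(n)\ep$.

Let $u_k$ be $\ep_k$-flat with $\ep_k\to0$, and let $w_k=(u_k-x_n)/\ep_k$ on $S(u_k)\cap Q_1^-$. Then $|w_k|\le1$. Denote by $\overline w$ and $\underline w$ the upper and lower half-relaxed limits on $Q_1^-\cap\{x_n\ge0\}$. After passing to a subsequence they coincide and are caloric in $\{x_n>0\}$.

Suppose that $\cL\phi<0$ and that $\overline w-\phi$ has a strict local maximum at $P\in\{x_n=0\}$. Then $\varphi_k=x_n+\ep_k(\phi+c_k)$ touches $u_k$ from above on $S(u_k)$ at points $P_k\to P$, for suitable constants $c_k$. These points lie on $\Gamma(u_k)$, and Lemma \ref{lem:visc} b) gives $\partial_n\phi(P)\ge0$. In the same way Lemma \ref{lem:visc} a) gives the opposite inequality for $\underline w$. Here we use that $\varphi_k$ increases in $x_n$, so that $u_k\ge\varphi_k$ on $S(u_k)$ implies $u_k\ge\varphi_k$ off $S(u_k)$.

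It follows that the even reflection of $\overline w$ is a viscosity subsolution of the heat equation: symmetrize a test function and subtract a small multiple of $x_n$. Likewise the reflection of $\underline w$ is a supersolution. They agree on $\partial_pQ^-_{3/4}$ outside $\{x_n=0\}$, which has caloric measure zero. By comparison both equal one caloric function $h$ in $Q^-_{3/4}$, and $w_k\to h$ uniformly on $S(u_k)\cap Q^-_{1/2}$. Since $|h|\le1$, $h(0)=0$ and $\partial_nh(0)=0$, we get
$$|u_k-x\cdot\nu_k|\le C(n)\ep_kr^2\quad\textrm{on }S(u_k)\cap Q^-_{2r}$$
for large $k$, where $\nu_k$ is the unit vector parallel to $(\ep_k\nabla'h(0),1)$. The claim follows if $C(n)r^{1-\alpha}\le1$.

{\bf Step 2 (Higher regularity):} Fix $p>n+2$ and $\alpha>1-1/p$. We iterate Step 1 at all free boundary points in $Q^-_{3/4}$ and use interior estimates. We find that $\Gamma$ is a graph and that $u$ is of parabolic class $C^{1+\alpha}$ up to $\Gamma$. Moreover $\nabla u$ is close to $e_n$, $|\nabla u|=1$ on $\Gamma$, and $|D^2u|+|\partial_tu|\le Cu^{\alpha-1}$.

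The rest is the hodograph method of \cite{KN} (cf. \cite{E}). The function $z$ defined by $u(y',z(y,t),t)=y_n$ lies in $W^{2,1}_p\cap C^{1+\alpha}$ and solves
$$\partial_tz=\Delta'z-\partial_n\frac{1+|\nabla'z|^2}{\partial_nz}\ \textrm{ in }\{y_n>0\}\>,\quad\partial_nz=\sqrt{1+|\nabla'z|^2}\ \textrm{ on }\{y_n=0\}\>.$$
Its tangential difference quotients solve a linear oblique derivative problem. The leading coefficients and the boundary coefficients are bounded in $C^\alpha$, and the first order coefficients in $L^p$. The $W^{2,1}_p$-estimates (\cite{Lie}) give $\nabla'z\in W^{2,1}_p$. So the Neumann data of $z$ are in $C^{1+\gamma}$ for some $\gamma>0$. The Schauder estimates yield $z\in C^{2+\gamma}$, and then $z\in C^\infty$.
\end{proof}

The following theorem extends \cite[Theorem 8.4]{AW}. Its constants do not depend on $L$.
\begin{theorem}\label{theo:flat}
There is $\sigma_0(n)>0$ such that the following holds. Let $u$ be a solution with $(0,\rho^2)\in\Gamma$ and
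$$u=0\ \textrm{ in }Q_\rho\cap\{x_n\le-\sigma\rho\}\>,\qquad|\nabla u|\le M\ \textrm{ in }Q_\rho\>.$$
If $\sigma\le\sigma_0$ and $M\le1+\sigma_0$, then $\Gamma$ is the graph of a $C^\infty$-function in $B_{\rho/2}\times(-\rho^2/2,\rho^2]$. If $M$ is arbitrary and $\sigma\le\sigma(n,M)$, the same is true in $Q^-_{c\rho}(0,\rho^2)$ with $c=c(n,M)$.
\end{theorem}
\begin{proof}
Let $\rho=1$ and $P=(0,1)$, and let $u_k$ satisfy the assumptions with $\sigma_k\to0$ and $\limsup M_k\le1$. A subsequence converges locally uniformly in $B_1\times(-1,1]$ to a subcaloric function $v$ with $0\le v\le(x_n)_+$.

Suppose that $v\not\equiv(x_n)_+$. By Hopf's lemma, $v\le(1-2\kappa)(x_n)_+$ in $Q^-_r(P)$ for some $\kappa\in(0,1/2)$ and $r<\kappa/n$. The function
$$\varphi=(1-\kappa)x_n+|x'|^2+(1-t)-nx_n^2$$
satisfies $\cL\varphi=-1$, and it exceeds $v$ on $\overline{Q_r^-(P)}\cap\{x_n\ge0\}$ except at $P$. Since $P\in S(u_k)$, the maximum of $u_k-\varphi$ over $S(u_k)\cap\overline{Q^-_r(P)}$ is attained at points $P_k\to P$. They lie on $\Gamma(u_k)$, so $|\nabla\varphi(P_k)|\ge1$ by Lemma \ref{lem:visc}. This is a contradiction.

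Hence $v=(x_n)_+$. For large $k$, Proposition \ref{prop:flat} applies at scale $1/8$ at every free boundary point in $B_{3/4}\times(-3/4,1]$. This proves the first statement. For the second, Lemma \ref{lem:grad} gives $|\nabla u|\le1+\sigma_0$ in a cylinder $Q^-_r(P)$ with $r=r(n,M)$.
\end{proof}

\begin{lemma}\label{lem:forward}
a) If a solution satisfies $u(\cdot,0)\ge x_n$, then $u\ge x_n$ for all $t\ge0$.

b) Let solutions $u_k$ converge to a solution which equals $(x_n)_+$ in $\{t\le0\}$. Then each compact set is free of singular points of $u_k$ for large $k$.
\end{lemma}
\begin{proof}
Let $\varphi=(1+\ep)x_n-\ep(|x|^2+(2n+1)t+1)$ for $0\le t\le T$ and small $|\ep|$. Then $\cL\varphi=\ep$, and $\varphi(\cdot,0)-x_n$ has the sign of $-\ep$. On $\{\varphi=0\}$,
$$|\nabla\varphi|^2=(1+\ep)^2-4\ep^2((2n+1)t+1)\>.$$
For $\ep>0$, Lemma \ref{lem:visc} a) excludes a first contact of $\varphi$ with $u$ from below. This proves a).

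For $\ep<0$, Lemma \ref{lem:comp} shows that the limit in b) is at most $\varphi_+$. Together with a), the limit is $(x_n)_+$ for all $t$. By Lemma \ref{lem:density} and upper semicontinuity, $\Gamma(u_k)$ accumulates only on $\{x_n=0\}$. As $\chi_k\to0$ in $\{x_n<0\}$, the functions $u_k$ vanish on each compact subset of this half-space for large $k$. Now apply Proposition \ref{prop:flat} at a large scale.
\end{proof}

\begin{proposition}\label{prop:strat}
Every solution satisfies $\dim(\Sigma\setminus\Sigma_1)\le n-1$.
\end{proposition}
\begin{proof}
We argue as in \cite{White}. Fix $b\ge2$ and $\kappa>0$. Let $F\subset\Sigma$ be a set on which $\Theta_0\le\Theta(X)\le W_X(r_0^2)\le\Theta_0+\ep$, where $\Theta_0\le1-\kappa$. We claim that if $\ep$ is small, then for $X\in F$ and $r\le\ep r_0$ the set $F\cap Q_r(X)$ is covered by $C(n)b^{n-1}$ cylinders of radius $r/b$.

Otherwise we rescale and pass to the limit $\ep\to0$. We obtain a solution $u_0$ and a compact set $F_0$, the Hausdorff limit of the rescaled sets. At all points of $F_0$, $W$ is a constant in $[e^{-2},1)$. Place the origin at a latest point of $F_0$. Then $u_0\not\equiv0$ in $\{t<0\}$, and (\ref{spine}) holds for all $Y\in F_0$.

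If $F_0\subset\{t=0\}$, then $F_0$ spans a proper subspace of $\R^n$, because $\sqrt{-t}$ is not caloric. If not, $u_0$ is a stationary cone in $\{t<0\}$. A stationary cone of density less than $1$ that depends on at most two variables is $(x\cdot\nu)_+$, and Lemma \ref{lem:forward} b) excludes this. So the space projection of $F_0$ spans at most $n-3$ dimensions. In both cases $F_0$ has a covering as claimed, and so do the approximating sets.

By iteration, $\dim F\le n-1+C(n)/\log b$. For each $b$, countably many such sets cover $\Sigma\setminus\Sigma_1$.
\end{proof}

\section{The maximal solution}
From now on, initial data are functions $u^0\in C^{0,1}_0(\R^n)$ with $u^0\ge0$ and $u^0\not\equiv0$.
\begin{definition}
A solution in $\R^n\times(0,\infty)$ {\em has initial data $u^0$} if it extends continuously with $u(\cdot,0)=u^0$, the set $S(u)\cap\{t\le T\}$ is bounded for each $T$, and the closure of $S(u)$ meets $\{t=0\}$ exactly in $\supp u^0$. We write $u\prec v$ if $u<v$ on the closure of $\{u>0\}$.
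\end{definition}
The condition on the support rules out the positive solution of the heat equation. For viscosity solutions, a comparison principle of the following type is due to I.C. Kim \cite{Kim}.
\begin{lemma}\label{lem:order}
If $u,v$ are solutions with initial data $u^0\prec v^0$, then $u\prec v$.
\end{lemma}
\begin{proof}
By compactness there are $t_1,\kappa>0$ such that $u<(1-\kappa)v-\kappa$ on $S(u)\cap\{t\le t_1\}$. For $t\ge t_1$ we have $|\nabla v|\le1+C_1v$ by Lemma \ref{lem:grad}. Apply Lemma \ref{lem:comp} to $\varphi=(1-\kappa)v-\delta$, where $0<\delta<\min(\kappa,\kappa/C_1)$. At a contact point $v>0$, so $\varphi$ is caloric near it. Where $\varphi=0$ we have $|\nabla\varphi|\le1-\kappa+C_1\delta<1$.
\end{proof}

\begin{proposition}\label{prop:max}
Among the solutions with initial data $u^0$ there is a largest one, the {\em maximal solution} $u$. It is the locally uniform limit of solutions $u^j$ with $u\prec u^j$ and a common constant $L$. It is also a limit of solutions of (\ref{perturb}) whose initial data converge uniformly to $u^0$.
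\end{proposition}
\begin{proof}
We use the following result (\cite{CV} and \cite{W}; see also \cite[Section 3]{AW}). Let $u_\varepsilon$ solve (\ref{perturb}) with data $v^0\in C^{0,1}_0$, and let $\chi_\varepsilon=2\int_0^{u_\varepsilon/\varepsilon}\beta$. Then $|\nabla u_\varepsilon|\le L$, with $L$ depending only on $n$, $\beta$ and $\|v^0\|_{C^{0,1}}$. A subsequence of $(u_\varepsilon,\chi_\varepsilon)$ converges to a solution $(v,\chi)$ as in Lemma \ref{lem:compact}, and $u_\varepsilon\to v$ locally uniformly up to $t=0$.

We check the condition on the support. The energy identity for (\ref{perturb}) gives $\frac d{dt}\int(|\nabla u_\varepsilon|^2+\chi_\varepsilon)\zeta^2\le2L^2\int|\nabla\zeta|^2$. Hence $E(\cdot,t)\to0$ in $L^1_{\rm loc}(\R^n\setminus\supp v^0)$ as $t\to0$. By monotonicity,
$$W_X\le(1+L^2)\int_{\supp v^0}G(y-x,t)\,dy\>.$$
By Lemma \ref{lem:density} there is no free boundary in $\{\dist(x,\supp v^0)>C\sqrt t\}$. On a component of this set $v$ cannot be positive, because then $E\ge1$ down to $t=0$. So $v$ vanishes there, and $v$ has initial data $v^0$.

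Now let $u^j$ be such a limit for the data $u^0_j=(u^0+1/j-\dist(\cdot,\supp u^0))_+$. Since $u^0\prec u^0_{j+1}\prec u^0_j$, we have $u^{j+1}\prec u^j$. The limit $u$ is a solution with initial data $u^0$, and $u\prec u^j$. Any other solution with these data lies below every $u^j$, hence below $u$. The last statement follows by taking a diagonal sequence.
\end{proof}

\section{Ordered solutions separate}\label{sec:sep}
In this section $u\prec v$ are solutions, and $|\nabla v|\le1+v$ in the cylinders considered. By Lemma \ref{lem:grad} this holds after rescaling to a small scale. We say that $u$ and $v$ are {\em $\delta$-separated} on a set $A$ if $v\ge u+\delta$ on $A\cap S(u)$.

The first lemma is a weak Harnack inequality. It carries a separation through regions where $u$ is small, whatever the shape of the zero set.
\begin{lemma}\label{lem:harnack}
Let $Q=B\times(t_1,t_2]$, let $A\subset\overline Q$ be closed, and let $\phi$ solve $-\cL\phi=\chi_A$ in $Q$ with $\phi=0$ on $\partial_pQ$. Suppose that $u$ and $v$ are $\delta$-separated on $A$, where $\delta\le1/2$, and that $u\le\eta$ in $Q\setminus A$. Then, with $c=c(Q)>0$,
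$$v-u\ge\delta\big(c\phi-2\eta-2\delta\big)\quad\textrm{on }S(u)\cap Q\>.$$
\end{lemma}
\begin{proof}
Choose $c$ such that $c\phi\le1/2$ and $c|\nabla\phi|\le1$, and put
$$\varphi=v-c\delta\phi-2\delta\min(v-\eta-\delta,0)\>.$$
On $S(u)\cap\partial_pQ$ we have $\varphi\ge v>u$. At a contact point $0<v-u\le\delta/2$. So the point is not in $A$, and $0<v<\eta+\delta$ there. Hence $\varphi$ is caloric near it. If in addition $u=0$, then $v\le\delta/2$ and $|\nabla\varphi|\le(1-2\delta)(1+\delta/2)+\delta<1$. Now apply Lemma \ref{lem:comp}.
\end{proof}

The next proposition is the core of the paper. The barrier is the heat potential of the measure $\cL v$.
\begin{proposition}\label{prop:gain}
Let $u_i\prec v_i$ be $\delta_i$-separated on $Q_3$, where $\delta_i\to0$. Suppose that
$$v_i\le\eta_i\ \textrm{ in }Q_3\>,\qquad\cL v_i(Q_1)\ge c_0\eta_i>0\>,$$
and that one of the following holds:

a) $\eta_i\to0$;

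b) $\eta_i$ is constant and $v_i\to\theta|x_n|$ uniformly in $Q_3$, where $0<\theta<1$.

\noindent Then for every $M$ and all large $i$, $u_i$ and $v_i$ are $M\delta_i$-separated on $\overline{B_1}\times[2,3]$.
\end{proposition}
\begin{proof}
We drop the index $i$ and assume that $M\ge1$.

{\bf Step 1 (The barrier):} Let $Q=B_2\times(-4,4]$, and let $\zeta\in C_0^\infty(Q_{3/2})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $Q_1$. Define $\Phi$ by
$$\cL\Phi=v\,\cL\zeta+2\nabla\zeta\cdot\nabla v\ \textrm{ in }Q\>,\qquad\Phi=0\ \textrm{ on }\partial_pQ\>.$$
The right-hand side is bounded, so $\Phi$ is bounded in $W^{2,1}_p(Q)$ for all $p<\infty$. The function $\psi=\Phi-\zeta v$ vanishes on $\partial_pQ$ and solves $-\cL\psi=\zeta\,\cL v$. Hence $\psi$ is caloric in $\{v>0\}$, and
\begin{equation}\label{psi}
\psi\ge0\ \textrm{ in }Q\>,\qquad\psi\ge c(n)c_0\eta\ \textrm{ on }\overline{B_1}\times[2,3]\>.
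\end{equation}
Let $a=M\delta/\eta$ and $\varphi=v-\delta/2-a\psi$. We will show that $\varphi>u$ on $S(u)\cap Q$. By (\ref{psi}) this gives the separation $c(n)c_0M\delta$, which suffices as $M$ is arbitrary.

The function $\varphi$ is caloric near $S(u)\cap Q$, and $\varphi>u$ on $S(u)\cap\partial_pQ$. By Lemma \ref{lem:comp} we only have to check that $|\nabla\varphi(Y)|<1$ at a point $Y\in S(u)\cap Q$ with $\varphi(Y)=0$. At such a point $(1+a\zeta)v=\delta/2+a\Phi$. If $|\nabla v(Y)|\le1-Kv(Y)$, then at $Y$
$$|\nabla\varphi|\le(1+a\zeta)(1-Kv)+a\big(v|\nabla\zeta|+|\nabla\Phi|\big)\>.$$
This is less than $1$ provided that
\begin{equation}\label{goal}
K\Big(\frac\eta{2M}+\Phi\Big)>\zeta+v|\nabla\zeta|+|\nabla\Phi|\quad\textrm{at }Y\>.
\end{equation}

{\bf Step 2 (Case b):} Fix a small $m>0$. For large $i$ we have $|\nabla v|\le(1+\theta)/2$ on $\{v=m\}$ in compact subsets of $Q_3$, and $v(Y)=\delta/2+a\psi(Y)<m$. By Lemma \ref{lem:grad} we may take $K=(1-\theta)/2m-C$. Since $\Phi\ge0$ and the right-hand side of (\ref{goal}) is bounded, (\ref{goal}) holds if $m$ is small enough.

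{\bf Step 3 (Case a):} By (\ref{square}), $\|\nabla v\|_{L^2(Q)}\le C\eta$. As $\nabla v$ is bounded, $\Phi\to0$ in $W^{2,1}_p(Q)$ for all $p<\infty$. So the parabolic Lipschitz constant of $\Phi$ tends to $0$, and the right-hand side of (\ref{goal}) is $\zeta(Y)+o(1)$.

Let $\ep=1/(40M)$, and for a constant $R$ let
$$m=\sup_{Q^-_{R\eta}(Y)}v+\ep\eta\le2\eta\>.$$
Apply Lemma \ref{lem:grad} in $Q^-_{R\eta}(Y)$ with the coefficient $(1-\ep)/m$; the set $\{v=m\}$ is empty there. If $R=R(\ep)$ is large, the error $C(\ep)/R\eta$ is at most $\ep/m$. So we may take $K=(1-2\ep)/m$.

By (\ref{psi}) we have $\zeta v\le\Phi$. On $Q^-_{R\eta}(Y)$ the oscillation of $\zeta$ is $O(\eta)$ and that of $\Phi$ is $o(\eta)$. Therefore $\zeta(Y)m\le\Phi(Y)+2\ep\eta$ for large $i$. (This is trivial if $\zeta(Y)=0$; otherwise the small cylinder lies in $Q$.) It follows that at $Y$
$$K\Big(\frac\eta{2M}+\Phi\Big)\ge(1-2\ep)\Big(\zeta+\frac1{4M}-\ep\Big)\ge\zeta+\frac1{8M}\>,$$
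which proves (\ref{goal}) for large $i$.
\end{proof}

\section{Timelike scales are rare}\label{sec:timelike}
In this section $u$ is a maximal solution, and $u^j$ is the sequence of Proposition \ref{prop:max}. We fix an integer $b\ge6$ and put $r_k=b^{-k}$.
\begin{definition}\label{uniform}
Let $F\subset\Sigma_1$ be relatively compact in $\R^n\times(0,\infty)$. We call $F$ {\em $(\Lambda,\ep)$-uniform} if, for some $r_0>0$, it satisfies (\ref{pinch}) and one of the following holds at all $X\in F$:

a) $\theta(X)=0$ and $\eta_X(r_0)\le\ep r_0$;

b) $1/\Lambda\le\theta(X)\le1-1/\Lambda$, and for each $r\le r_0$ there is a unit vector $\nu$ such that $\big|u_{X,r}(Y)-\theta(X)|y\cdot\nu|\big|\le\ep$ for $Y\in Q^-_{1/\ep}$;

c) $\theta(X)=1$.

\noindent An index $k\ge1$ is {\em timelike} for $X\in F$ if there is $Y\in F$ with
$$|y-x|\le nr_{k-1}\quad\textrm{and}\quad30r_k^2\le s-t\le r_{k-1}^2\>.$$
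We denote by $T_X(m)$ the number of timelike indices $k\le m$.
\end{definition}
By Theorem \ref{freq} and Lemma \ref{lem:class}, $\Sigma_1$ is a countable union of $(\Lambda,\ep(\Lambda))$-uniform sets with integers $\Lambda\ge2$, however we choose $\ep(\Lambda)>0$.

\begin{lemma}\label{lem:one}
In case c), each $X\in F$ has only finitely many timelike indices.
\end{lemma}
\begin{proof}
We first observe the following. Let $v$ be a solution in $\R^{n+1}$ with $v(\cdot,0)\ge|x_n|$ and $v(0,s)>0$ for small $s>0$. Then $v>0$ in $\{t>0\}$. Indeed, $v\ge|x_n|$ for $t\ge0$ by Lemma \ref{lem:forward}, and $|\nabla v|\le1$. If $v(Y)=0$ with $s>0$, then $v=|x_n|$ on the line through $Y$ in direction $e_n$. By the strong maximum principle $v=|x_n|$ for $0<t\le s$, a contradiction. In particular $v$ is caloric in $\{t>0\}$, and
\begin{equation}\label{heal}
v(0,1)\ge\int|x_n|\,G(x,1)\,dx=2/\sqrt\pi>1\>.
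\end{equation}

Let $\rho_j=\inf\{\rho>0:u^j(x,t+\rho^2)\le\rho\}$. This is positive since $u^j(X)>0$. Suppose that $\rho_j\to0$ along a subsequence. A limit $v$ of $u^j_{X,\rho_j}$ lies above a blow-up limit of $u$, so $v(\cdot,0)\ge|x_n|$ after a rotation. Moreover $v(0,s)\ge\sqrt s$ for $s\le1$ and $v(0,1)=1$. This contradicts (\ref{heal}).

Letting $j\to\infty$ we obtain $u(x,t+\rho^2)\ge\rho$ for all small $\rho$. So every blow-up limit of $u$ at $X$ is positive in $\{t>0\}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:rare}
For all $b$ and $\Lambda$ there is $\ep>0$ such that each point $X$ of a $(\Lambda,\ep)$-uniform set satisfies $\liminf_{m\to\infty}T_X(m)/m\le1/b$.
\end{proposition}
\begin{proof}
We may assume that $X$ has infinitely many timelike indices, so we are in case a) or b). Let $v=u^j$ and $w=v-u$. We consider only indices $k\ge k_0$. Here $k_0$ is so large that $r_{k_0}\le\ep r_0$, and that for all $j$ the functions $v_{X,r_k}$ satisfy the gradient bound of Section \ref{sec:sep} in $Q_{1/\ep}$. The constants $c,C$ may now depend on $b$ and $\Lambda$, but not on $\ep$, $j$, $k$ or the number $M$ below. Working {\em at scale $k$} means replacing $u,v$ by $u_{X,r_k},v_{X,r_k}$.

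{\bf Step 1 (Reduction to a recursion):} We will define numbers $\delta_k=\delta_k(j)\in[0,1]$ and, for large $j$, indices $k^*(j)\to\infty$ with these properties:

(i) $\delta_{k-1}\ge c\,\delta_k$ for $k>k_0$, and $\delta_{k^*}\ge c$, where $c<1$.

(ii) For each $M$ there is $c_M>0$ such that, if $\ep$ is small enough, $\delta_{k-1}\ge\min(M\delta_k,c_M)$ for all timelike $k\in(k_0,k^*]$.

(iii) $\delta_{k_1}(j)\to0$ as $j\to\infty$, for some fixed $k_1\ge k_0$.

Assume this for the moment. Take $M=c^{-b}$ and $\kappa=\min(c,c_M/M)$. Let $m=m(j)\le k^*$ be the least index $m\ge k_1$ with $\delta_m\ge\kappa$. By (i) and (iii), $m(j)\to\infty$. For $k_1<k<m$ we have $M\delta_k\le c_M$, so (i) and (ii) give
$$1\ge\delta_{k_1}\ge\kappa\,c^m\,M^{T_X(m)-k_1-1}\>.$$
Thus $T_X(m)\le m/b+O(1)$ along the sequence $m(j)$, as claimed.

{\bf Step 2 (Case b):} Let $\nu_k$ be the vector belonging to $r_k$ in Definition \ref{uniform}. We work at scale $k$ with $\nu_k=e_n$. By (\ref{holder}), $u(\cdot,t)\ge\theta|x_n|-\ep-C\sqrt t$ in $B_{1/\ep}$ for $t\ge0$. So there is $\lambda=\lambda(n,L,\Lambda)$ such that $u>0$ in
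$$\mathcal P=\{|x|<1/\ep,\ t>1,\ |x_n|>\lambda\sqrt t/2\}\>.$$
We define $\delta_k=\min(1,w(\lambda e_n,2),w(-\lambda e_n,2))$, the values being taken at scale $k$. The two points that define $\delta_{k-1}$ are then $(\pm\lambda b\nu_{k-1},2b^2)$. For small $\ep$ they lie well inside $\mathcal P$, one in each half. Since $w\ge0$ is caloric in $\{u>0\}$, Harnack's inequality gives $\delta_{k-1}\ge c\delta_k$. As $v(X)>0$, we have $\delta_k=1$ for all large $k$, and we choose such an index $k^*\ge j$. This proves (i). Property (iii) holds because $u^j\to u$.

Suppose that (ii) fails for some $M$. Then there is a sequence of configurations, each at a timelike scale $k$, with $\ep\to0$, $\delta_{k-1}\to0$ and $\delta_{k-1}<M\delta_k$. By (i), $\delta_k\to0$. Using condition b) at both $X$ and $Y$, we see that along a subsequence $u\to\theta|x_n|$ in $\{t\le30\}$, where $0<\theta<1$.

Since $\delta_{k-1}\to0$, Harnack's inequality shows that $w\to0$ on one side, say in $\{x_n<0,\ t<30\}$. A limit $v_\infty$ of $v$ satisfies $v_\infty\ge\theta|x_n|$ for $t<30$, with equality in $\{x_n\le0\}$. By 2) its normal derivative on the other side of $\{x_n=0\}$ is also $\theta$. Hopf's lemma gives $v_\infty=\theta|x_n|$ for $t<30$.

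Let $Q=B_4\times(3,22]$ and $A=\overline Q\cap\{|x_n|\ge\ell\}$. Far along the sequence we have $w\ge c(\ell)\delta_k$ on $A$ by Harnack's inequality, and $u\le2\ell$ in $Q\setminus A$. For a small fixed $\ell$, Lemma \ref{lem:harnack} shows that $u$ and $v$ are $c\delta_k$-separated on $Q_3(0,13)$. By Proposition \ref{prop:gain} b), $w(\pm e_n,15)/\delta_k\to\infty$. Harnack's inequality in $\{x_n\ne0,\ t<30\}$ and in $\mathcal P$ now yields $\delta_{k-1}/\delta_k\to\infty$, a contradiction.

{\bf Step 3 (Case a):} We work at scale $k$ and put $h=\eta_X(r_k)/r_k\le\ep$ and $R=3nb$. By Lemma \ref{lem:growth}, $u\le C_0h$ in $Q_{2R}$. By (\ref{doubling}), the values of $h$ at consecutive scales are comparable. Let $\delta_k$ be the largest $\delta\in[0,1]$ such that $u$ and $v$ are $\delta h$-separated on $\overline{B_1}\times[2,3]$. Lemma \ref{lem:harnack} in $Q_{2R}$ gives the following statement.

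\smallskip
\noindent\textsl{Claim:} Let $\delta\le1$, and let $u,v$ be $\delta h$-separated on a closed subset of $\overline{Q_R}\cap\{t\le t'\}$ of measure at least $\gamma$. If $\ep$ is small in terms of $\gamma$, then they are $c\gamma\delta h$-separated on $\overline{B_R}\times[t'+1,R^2]$.
\smallskip

In particular $u$ and $v$ are $c\delta_kh$-separated on $\overline{B_R}\times[4,R^2]$. This gives $\delta_{k-1}\ge c\delta_k$. For a timelike index $k_1$ it also gives $c\delta_{k_1}h\le w(Y)$, and (iii) follows.

Let $k'=k'(j)$ be the least index $k\ge k_0$ such that $\sup_{Q_R}v>4C_0h$ at scale $k$. It exists because $v(X)>0$, and $k'\to\infty$ because $u^j\to u$. At scale $k'$ we have $v\le Ch$ in $Q_{bR}$ by minimality. The local maximum estimate for the subcaloric function $(v-2C_0h)_+$ shows that $\{v\ge2C_0h\}\cap Q_{R+1}$ has measure at least $c$. On this set $w\ge C_0h$. Put $k^*=k'-p$, where $p\ge1$ is the least integer with $b^p\ge R+1$. At scale $k^*$ the set lies in $Q_1$, and the Claim yields $\delta_{k^*}\ge c$. This completes (i).

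Finally let $k\le k^*$ be timelike, with the point $Y$. At scale $k$ we have $v\le4C_0h$ in $Q_R\supset Q_3(Y)$. Lemma \ref{lem:growth}, applied at $Y$, gives $\cL u(Q^-_{1/2}(Y))\ge ch$. Testing with a cut-off function we find that
$$\int_{Q_1(Y)}w\ge ch\qquad\textrm{or}\qquad\cL v(Q_1(Y))\ge ch\>.$$
In the first case $w\ge ch$ on a subset of $Q_1(Y)$ of measure at least $c$. As $s+4\le2b^2$, the Claim gives $\delta_{k-1}\ge c$. In the second case we use that $u$ and $v$ are $c\delta_kh$-separated on $Q_3(Y)$. By Proposition \ref{prop:gain} a) they are $M'\delta_kh$-separated on $\overline{B_1(y)}\times[s+2,s+3]$, where $M'$ is as large as we like if $\ep$ is small. The Claim gives $\delta_{k-1}\ge c\min(1,M'\delta_k)$. This proves (ii).
\end{proof}

\section{Partial regularity}
It remains to count cubes, in the manner of the mean porosity estimates of \cite{KR}.
\begin{theorem}\label{theo:main}
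Let $u^0\in C^{0,1}_0(\R^n)$ be non-negative and not identically zero, and let $u$ be the maximal solution with initial data $u^0$. Then the singular set of $u$ in $\R^n\times(0,\infty)$ satisfies
$$\dim\Sigma\le n-1\>.$$
Outside this closed set $\partial\{u>0\}$ is a $C^\infty$-hypersurface, and (\ref{bernoulli}) holds classically. For every $n\ge1$ there is $u^0$ with $\dim\Sigma=n-1$.
\end{theorem}
\begin{proof}
{\bf Step 1 (The bound):} By Proposition \ref{prop:strat} we need only consider $\Sigma_1$. Fix $b$, and let $F$ be $(\Lambda,\ep)$-uniform, with $\ep$ so small that Lemma \ref{lem:plane} and Proposition \ref{prop:rare} apply. It suffices to show that $\dim F\le n-1+C(n)/\log b$.

We use the grid of half-open cubes of generation $k$, with side $r_k$ in space and $r_k^2$ in time. Let $P$ be a cube of generation $k-1$ that meets $F$, and let $t^*$ be the supremum of $t$ over $F\cap P$. Call one of its $b^{n+2}$ children {\em late} if it contains a point of $F$ with $t\ge t^*-31r_k^2$. By Lemma \ref{lem:plane}, for large $k$ there are at most $C(n)b^{n-1}$ late children. If $X\in F$ lies in a child that is not late, then $k$ is timelike for $X$.

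By Proposition \ref{prop:rare}, each $X\in F$ therefore lies, for infinitely many $m$, in a cube of generation $m$ whose line of descent contains at most $2m/b$ cubes that are not late. The number of such cubes of generation $m$ is at most
$$n_m=C_F\,2^m\,\big(C(n)b^{n-1}\big)^m\,b^{2(n+2)m/b}\>.$$
The series $\sum_mn_mr_m^d$ converges for $d>n-1+C(n)/\log b$. Hence $F$ has $d$-dimensional parabolic Hausdorff measure zero for these $d$.

{\bf Step 2 (Optimality, cf. \cite{GHV}):} Let $\ell=1/(4n)$ and
$$\varphi=\big(\ell^2-(|x|-1)^2-t\big)/4\ell\>.$$
On $\{\varphi\ge0,\ t\ge0\}$ we have $\cL\varphi<0$ and $|\nabla\varphi|\le1/2$. Take a radial $u^0$ with $u^0<\varphi(\cdot,0)$ on $\supp u^0$. The maximal solution is radial, and $S(u)\subset\{\varphi>0\}$ by Lemma \ref{lem:comp}. So $S(u)$ is bounded and avoids the axis $\{x=0\}$. Its latest points are singular, and they contain a sphere of dimension $n-1$.
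\end{proof}

\begin{corollary}\label{cor:weak}
Let $u$ be a maximal solution. For a.e. $t$ the time slice $\Sigma(t)$ has Hausdorff dimension at most $n-3$, and it is empty if $n\le2$. Moreover, for all $\zeta\in C_0^\infty(\R^{n+1})$,
$$\int_0^\infty\!\!\int_{\R^n}u\,(\Delta\zeta+\partial_t\zeta)\,dx\,dt+\int_{\R^n}u^0\zeta(\cdot,0)\,dx=\int_0^\infty\!\!\int_{\Gamma(t)}\zeta\,d\cH^{n-1}\,dt\>.$$
\end{corollary}
\begin{proof}
A cylinder of radius $r$ meets the slices of a time interval of length $2r^2$. So the first statement follows by integrating a covering of $\Sigma$ in time. By (\ref{square}), $\cL u(\Sigma)=0$. On the regular set $\cL u=\cH^{n-1}\lfloor\Gamma(t)\,dt$, since $|\nabla u|=1$ there.
\end{proof}
This is the integral identity that defines weak solutions in \cite{CV}. We do not claim the Lipschitz regularity of the whole free boundary which is also required there.

\begin{corollary}\label{cor:generic}
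Let $(u^0_\lambda)$ be initial data, indexed by an interval, with $u^0_\lambda\prec u^0_{\lambda'}$ for $\lambda<\lambda'$; an example is $u^0_\lambda=(u^0+\lambda)_+$ for $-\max u^0<\lambda<0$. For all but countably many $\lambda$ there is exactly one solution with initial data $u^0_\lambda$. For these $\lambda$ the solutions of (\ref{perturb}) with data $u^0_\lambda$ converge to it as $\varepsilon\to0$, and Theorem \ref{theo:main} and Corollary \ref{cor:weak} apply to the limit.
\end{corollary}
\begin{proof}
Let $u_\lambda$ be the maximal solution. For each $\lambda$ that admits another solution $\tilde u_\lambda$, the open set $\{(X,z):\tilde u_\lambda(X)<z<u_\lambda(X)\}$ is not empty. By Lemma \ref{lem:order} these sets are pairwise disjoint, so there are only countably many. By the proof of Proposition \ref{prop:max}, every subsequential limit of (\ref{perturb}) is a solution with the given data.
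\end{proof}

\end{document}
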